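# Most Edges Need Not Be Asked: Edge Coloring in Single-Exponential Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Given a simple graph on $n$ vertices and an integer $c$, the NP-hard Edge Coloring problem asks whether the edges can be partitioned into $c$ matchings. The known algorithms need $2^{\Theta(n^2)}$ time on dense graphs. We give a deterministic algorithm with running time $2^{O(n)}$. The same bound follows for Multi-STC without weak edges on triangle-free graphs. The main ingredient is an extension theorem: the edges inside a suitable weak expander constrain the rest of the graph by only one parity condition per color.

## 1 Introduction

Suppose that the relationships in a social network are to be sorted into $c$ types, and that two friends of the same type of one agent must know each other. This is Multi-STC without weak edges [20, 4]. If the network has no triangles, then every type is a matching and we obtain a classic problem.

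> **Edge Coloring**
> **Input:** A simple graph $G=(V,E)$ and an integer $c$.
> **Question:** Can $E$ be partitioned into $c$ matchings?

Bulteau, Grüttemeier, Komusiewicz, and Sorge [4] ask whether Multi-STC can be solved in $2^{O(n)}$ time, where $n=|V|$. They point out that this is open already for Edge Coloring. We settle the question for Edge Coloring.

**Related Work.** By Vizing's theorem [22], only the case where $c$ equals the maximum degree is of interest. This case is NP-hard [11]. It can be solved in $2^{|E|}n^{O(1)}$ time [3], and in $2^{|E|-3n/5}n^{O(1)}$ time with randomization [1]. Whether $2^{o(n^2)}$ time suffices is posed as an open problem in [14] and again in [15].

The list variants have $2^{\Omega(n^2)}$ lower bounds under the Exponential Time Hypothesis [14, 4]. Recent preprints report a refutation of that hypothesis; see [17]. We use no complexity assumption.

On the structural side, regular graphs of even order and large degree with strong spectral expansion have 1-factorizations [7, 6]. As in those works, we finish our colorings with König's theorem. Our expanders are much weaker, and they are attached to an arbitrary colored graph.

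**Our Results.**

**Theorem 1.** *Edge Coloring can be solved deterministically in $2^{O(n)}$ time.*

**Corollary 1.** *On triangle-free graphs, Multi-STC without weak edges can be solved in $2^{O(n)}$ time.*

The constant in the exponent is independent of the number of colors. It is very large, and the algorithm uses exponential space.

The algorithm finds certain expanding subgraphs, called pieces, and replaces each by parity constraints. What remains has a decomposition on which dynamic programming takes $2^{O(n)}$ time. Most of the work lies in proving that the replacement is safe (Theorem 2). To do so, we halve the number of colors repeatedly, preserving all cuts of the piece, until that number is constant. We then arrange that the last uncolored edges form regular bipartite graphs.

Several ideas are borrowed. Our rounding rests on the balancing lemma of Karingula and Lovett [12], which builds on Guo, Fang, and Lu [10], and on bitwise rounding [16]. Lemma 1 is a variant, with a different proof, of the cutset count of Easo, Severo, and Tassion [5]. The algorithm uses expander extraction as in [13], recursive separation as in [18], and representative sets [8].

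Section 2 fixes the notation. Sections 3 and 4 develop rounding in expanders. Section 5 proves the extension theorem, and Section 6 gives the algorithm.

## 2 Preliminaries

**Notation.** Auxiliary graphs may have parallel edges and loops. A loop counts twice in the degree. The set of edges leaving a vertex set $S$ is the cut $\delta(S)$. For edge weights $y$, let $\partial y(v)$ be the weighted degree of $v$. We identify sets with their indicator vectors, so $\partial F$ is the degree vector of the edge set $F$.

A *bond* is a cut whose two sides are connected. In a connected graph, every cut $\delta(S)$ is a disjoint union of bonds. Up to a constant, $1_S$ is then a signed sum of indicator vectors of their sides.

**Cells and Patches.**

**Definition 1.** An *instance with $k$ colors* is a simple graph of maximum degree at most $k$ whose vertices are partitioned into *cells*. Each cell $Q$ has a parity $\mathrm{par}(Q)$, and its degree sum satisfies $\deg(Q)\equiv k\,\mathrm{par}(Q) \pmod 2$. A *solution* is a proper $k$-edge-coloring in which every color covers $\mathrm{par}(Q)$ vertices of each cell $Q$, modulo 2.

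A *full vertex* is a singleton cell of degree $k$ and parity 1. *Merging* cells means taking their union and adding their parities.

**Definition 2.** A *patch* consists of an instance, a union $P$ of cells, a set $H$ of *uncolored* edges inside $P$, and a solution of the instance obtained by deleting $H$ and merging $P$. It is *solvable* if the original instance has a solution. The cells in $P$ other than full vertices are called *nodes*. They will always be independent sets.

For $v\in P$, let $L(v)$ be the set of colors missing at $v$. Let $h_c$ be the indicator vector of $\{v\in P: c\in L(v)\}$, and put $h_A=\sum_{c\in A}h_c$.

The edges with two given colors $a,b$ form paths and cycles. Every cell outside $P$ contains an even number of path ends. Pairing these ends within each cell joins the paths into closed structures and into *chains* with two ends in $P$. The chain ends are the vertices of $P$ that miss exactly one of $a,b$. *Flipping* a chain exchanges $a$ and $b$ on it. The result is again a patch, and within $P$ only the two ends change their lists. Properly coloring or recoloring an edge inside $P$ also preserves all parity conditions.

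**Covers.** The *cover* of a connected graph $J$ is $J$ itself if $J$ is bipartite, and its bipartite double cover otherwise. Let $\sigma=\pm1$ mark the two sides of the cover. For a vector $d$ on $V(J)$ and a vertex set $S$ of the cover, put $d\langle S\rangle=\sum_{v\in S}\sigma(v)d(v)$.

The *charge* of $d$ is this sum over the whole cover. We call $d$ *admissible* if its charge is zero. This is automatic when $J$ is not bipartite. For admissible $d$, the max-flow min-cut theorem gives
$$\|d\|_J:=\max_S \frac{|d\langle S\rangle|}{|\delta(S)|}=\min\{\|y\|_\infty:\partial y=d\}.$$

**Two Cited Results.**

**Fact 1** ([12, Lemma 1.4]). *Let $X$ be a finitely supported random vector such that $X$ and $X+6v_i$ have total variation distance at most $1/3$ for every $i$. Then there are signs $\xi_i$ such that $\mathbb{E}X+\sum\xi_iv_i$ lies in the convex hull of the support of $X$.*

**Fact 2.** *Let $J$ be 4-edge-connected, and let $y\in[1/4,3/4]^{E(J)}$ be such that $f=\partial y$ is integral with even sum. Then $f=\partial F$ for some edge set $F$.*

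Fact 2 follows from Tutte's $f$-factor theorem [21]. For disjoint $S,T$, the quantity $f(S)-f(T)+\sum_{v\in T}\deg_{J-S}(v)$ is at least a quarter of the number of edges leaving $S\cup T$. If $S\cup T\neq\emptyset$, this is at least the number of components of $J-S-T$. The case $S=T=\emptyset$ is the parity assumption.

**Constants.** Let $1/\eta$ be a large absolute integer, and put $\mu=\eta^5$ and $\varepsilon=\mu^2$. We then choose, in this order, a small $\alpha_0$, a large $k_0$, a large $K$, and a large $r_0$.

In Sections 3–5, $k$ is large, and $\tilde O$ hides powers of $\ln k$. Hidden constants may depend on the constants in the hypotheses. They never depend on the number of vertices.

## 3 Rounding in Expanders

**Definition 3.** Let $J$ have vertex weights $x\ge1$ with $\deg\le4kx$. Let $\alpha>0$ be a constant, $0.9\le\theta\le1$, and $\Gamma\ge k$. We call $J$ a *$(k,\alpha,\theta,\Gamma)$-expander* if there is a measure $\kappa\le kx$ on its vertices with $\kappa(V)\ge2\Gamma$ such that

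- **(E1)** $|\delta(S)|\ge\min\{\kappa(S),\kappa(V\setminus S)\}$ for all $S$;
- **(E2)** $|\delta(S)|\ge\alpha k\,x(S)^\theta$ whenever $\kappa(S)\le\Gamma$.

A *shore* is a side of a bond with $\kappa(S)\le\kappa(V)/2$. A graph is *good* if its cover is an expander. It is *plain* if it is simple, $x\equiv1$, and its maximum degree is at most $k$. It is *strong* if it is plain and good with $\theta\ge0.94$ and $\Gamma\ge k^{10}$.

A plain expander has minimum degree at least $\alpha k$. The cuts and bonds of a good graph are always taken in its cover.

### 3.1 Counting Bonds

Put $\mathcal E(f)=\sum_{uv\in E}(f(u)-f(v))^2+\sum_v\kappa(v)f(v)^2$.

**Lemma 1.** *Let $J$ be an expander and $1\le p\le\min\{k,\Gamma/k\}$. Let $J'$ arise from $J$ by identifying the vertices in each class of a partition whose classes have weight at least $p$. Put $\lambda=kp^{0.8}$. For every vertex $v$ of $J'$:*

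*a) $f(v)^2=O(\mathcal E(f)/\lambda)$ for all $f$. In particular, all bonds have $\Omega(\lambda)$ edges.*

*b) $\sum_{S\ni v}e^{-C|\delta(S)|/\lambda}\le1$ for some $C=O(\ln k)$, where $S$ ranges over the shores of $J'$.*

*Proof.* a) Assume $f(v)=1$, regard $f$ as a function on $J$, and put $g=(f-1/2)_+$. If the support of $g$ has measure above $\Gamma$, then $\mathcal E(f)\ge\Gamma/4$. Otherwise, put $s=\sum xg^{5/2}=\Omega(p)$. Applying (E2) to the level sets of $g^{9/4}$ and then Cauchy–Schwarz gives
$$\alpha k s^{0.9}\le\sum_{uw\in E}|g(u)^{9/4}-g(w)^{9/4}|=O\big(\sqrt{\mathcal E(f)ks}\big).$$
Thus $\mathcal E(f)=\Omega(ks^{0.8})$. For a shore $S$, we have $\mathcal E(1_S)\le2|\delta(S)|$ by (E1).

b) Add a root. Join it to each $u$ with conductance $\kappa(u)$, and to $v$ by an extra unit edge $e$. Let $N$ be the Laplacian with the root grounded.

For a shore $S\ni v$, write $N=N_0+M$, where $M$ comes from the edges other than $e$ that leave $S$. Their total conductance $c$ is at most $2|\delta(S)|$. By the matrix-tree theorem, $\det N_0$ is the total weight of the spanning trees that avoid these edges. Such a tree determines $S$, so $\sum_S\det N_0\le\det N$. It remains to bound
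$$\ln\frac{\det N}{\det N_0}=\int_0^1\frac{\nu(s)}s\,ds,\qquad \nu(s)=\operatorname{tr}\big(sM(N_0+sM)^{-1}\big).$$
The function $\operatorname{tr}(X(N_0+X)^{-1})$ is monotone on positive semidefinite matrices $X$. Hence $\nu(s)\le\nu(1)=O(c/\lambda)$ by a).

For a second bound, let $D$ be the diagonal of $M$, so that $M\preceq2D$. Suppose that $h^\top(N_0+2sD)h\le1$, and assume $m=\max|h|=\max h$. Both sides of the bond are connected, and each contains a vertex with $|h|\le1$. So every unit interval in $[1,m]$ contains a value of $h$.

For a value $a\ge2$, the function $f=(1-|h-a|)_+$ satisfies $f^\top N_0f\le1$ and $f^\top Nf=\Omega(\lambda)$. Thus the vertices with $|h-a|<1$ have $D$-mass at least 1. It follows that $m=O(1)$ or $h^\top Dh=\Omega(m^3)$, and so $m=O(s^{-1/3})$.

The diagonal entries of $(N_0+2sD)^{-1}$ are therefore $O(s^{-2/3})$, and monotonicity gives $\nu(s)=O(cs^{1/3})$. Splitting the integral at $s=\lambda^{-3}$ bounds it by $O(c\ln\lambda/\lambda)$. ∎

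### 3.2 Coarse Bonds and Thin Sets

**Lemma 2.** *Let $J$ be a plain expander and $k^{0.005}\le p\le\sqrt k$. Suppose that every vertex $v$ has $\Theta(\deg(v)/p)$ neighbors in a set $C$. Then there are $\Omega(k/p)$ maps $\pi:V(J)\to C$ whose fibers have size $\Omega(p)$ and which send each vertex to pairwise distinct neighbors.*

*Proof.* Each vertex independently picks a random sequence of distinct neighbors in $C$. Each fiber has expected size $\Omega(p)$ and is less than half as large with probability $e^{-\Omega(p)}$. Each such event depends on $k^{O(1)}$ others, so the local lemma applies. ∎

Let $H$ be strong. By the local lemma, its cover can be partitioned into $p=\lfloor\sqrt k\rfloor$ sets $C$ as in Lemma 2. Fix the resulting $\Omega(k)$ maps. The bonds and shores of the quotients by their fibers are called *coarse*.

An edge is used by at most two maps. So for every $S$, some map $\pi$ yields a set $S'=\pi^{-1}(S)$ with
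$$|S\triangle S'|=O(|\delta(S)|/k),\qquad|\delta(S')|=O(|\delta(S)|).\tag{1}$$
Let $\|d\|_{\rm co}$ be the maximum of $|d\langle S\rangle|/|\delta(S)|$ over the coarse shores. By (1), every admissible $d$ satisfies
$$\|d\|_H=O(\|d\|_{\rm co}+\|d\|_\infty/k).\tag{2}$$

A vertex set $Z$ is *$\zeta$-thin* if every vertex has at most $\zeta k$ neighbors in $Z$ and every coarse bond $F$ has at most $\zeta|F|$ edge ends over $Z$.

A subgraph $H'$ is *$\Lambda$-faithful* if every vertex set $S$ of its lift to the cover has an extension $S^*$ with $|\delta_H(S^*)|\le\Lambda|\delta_{H'}(S)|$. Here $S^*$ must agree with $S$ on the lift and lie within distance two of $S$.

**Lemma 3.** *Let $H$ be strong and let $Z$ be $o(1)$-thin. Then $H-Z$ is 2-faithful, even after deleting an edge set that contains an $o(1)$ fraction of every cut of $H$.*

*Proof.* Extend $S$ over $Z$ to a set $S^*$ with minimum cut. Then each $z$ over $Z$ meets exactly $g_z(S^*)$ cut edges, where $g_z(T)=\min\{|N(z)\cap T|,|N(z)\setminus T|\}$. If $z\in S^*$, then $z$ has a neighbor in $S$. Take $S'$ from (1) for $S^*$. If $Z$ is $\zeta$-thin, then
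$$\sum_zg_z(S^*)\le\sum_zg_z(S')+\zeta k|S^*\triangle S'|=O(\zeta|\delta(S^*)|).\qquad∎$$

**Lemma 4.** *Let $H$ be strong and let $H'$ be $\Lambda$-faithful. Then $\|d\|_{H'}\le\Lambda\|d\|_H$ for admissible $d$ supported on $V(H')$. Suppose also that the degrees of $H'$ lie in $[\beta k',k']$, where $k^{0.98}\le k'\le k$ and $\Lambda\le k^{1.015}/k'$. Then $H'$ is good with parameters $(k',\beta/2,\theta-0.02,\Gamma/k^7)$.*

*Proof.* The first statement is immediate. For the second, let $k^7\kappa'(v)$ be the measure of the ball of radius two around $v$. These balls cover all vertices, and
$$\kappa(S^*)\le k^7\kappa'(S)\le2k^2\big(\kappa(S^*)+2k^2|\delta_H(S^*)|\big).$$
The upper bound also holds for the complements, which gives (E1).

A set with $|S|\le\beta k'/2$ has a cut of size at least $\beta k'|S|/2$, because $H'$ is simple. For larger sets with $\kappa'(S)\le\Gamma/k^7$, the cut has size at least $\alpha k|S|^\theta/\Lambda\ge k'|S|^{\theta-0.02}$. ∎

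### 3.3 Simultaneous Rounding

A *test* on an index set $I$ is a vector $\tau\in[-1,1]^I$ together with a number $w_\tau\ge1$. A family of tests is *tame* if $\sum_{\tau:\tau_i\ne0}e^{-w_\tau}\le k^{O(1)}$ for every $i$. Unions of $k^{O(1)}$ tame families are tame. We use mainly two kinds.

- *Local tests.* Each index lies in $k^{O(1)}$ supports, and $w_\tau=1$.
- *Bond tests.* For each bond $F$ of a graph $J'$ as in Lemma 1, we take $k^{O(1)}$ vectors supported on the edges of $F$ or, if $J$ is plain, on their endpoints. Here $w_\tau=\tilde O(|F|/\lambda)$.

A vector $d$ on a good graph is *balanced* if $|d\langle S\rangle|=\tilde O(|\delta(S)|/k)$ for all shores and, if the graph is strong, $\|d\|_{\rm co}=\tilde O(k^{-1.2})$. An admissible balanced vector has norm $\tilde O(1/k)$.

**Lemma 5.** *Let a tame family on $I$ be given. For good graphs $J_1,J_2,\dots$ and $i\in I$, let $d_i^j$ be vectors on $J_j$ with $\sum_j\|d_i^j\|_1=O(1)$ and with $k^{O(1)}$ nonzero entries for each $i$.*

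*a) There are signs $\xi_i$ such that $|\langle\tau,\xi\rangle|=\tilde O(\|\tau\|_2\sqrt{w_\tau})$ for all tests, and every $\sum_i\xi_id_i^j$ is balanced.*

*b) Let $z\in[0,1]^I$ have integral sums on the blocks of a partition of $I$. There is a $z'\in\{0,1\}^I$ with the same block sums that agrees with the integral entries of $z$, such that every $\sum_i(z'_i-z_i)d_i^j$ is balanced and*
$$|\langle\tau,z'-z\rangle|=\tilde O\Big(\sqrt{\langle|\tau|,z\rangle w_\tau}+w_\tau\Big)\quad\text{for all tests.}$$

*Proof.* a) First consider vectors $v_i$ of norm at most 1 and finitely many vectors $a$ with numbers $w_a\ge1$. Assume $\sum_{a\not\perp v_i}e^{-w_a}\le1$ for all $i$. Let $X$ be a standard Gaussian conditioned on the body
$$\mathcal K=\{g:|\langle a,g\rangle|\le10\|a\|\sqrt{w_a}\text{ for all }a\},$$
which we may intersect with a huge cube.

By Šidák's inequality [19], conditioning on symmetric slabs makes each $|\langle a,X\rangle|$ stochastically smaller. Hence, for $u=v_i/20$, the total variation distance of $X$ and $X+u$ is at most
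$$\Pr[X+u\notin\mathcal K]+\mathbb E|\langle X,u\rangle|+\|u\|^2/2<1/10.$$
Round $X$ and the $v_i$ to a fine grid, apply Fact 1, and let the mesh tend to zero. This gives signs with $\sum\xi_iv_i\in120\mathcal K$.

Now let $N_j$ be the matrix of $\mathcal E$ on the cover of $J_j$. Let $v_i$ consist of the unit vector $e_i$ and the vectors $\sqrt kN_j^{-1/2}(\sigma d_i^j)$. By Lemma 1a), $\|v_i\|=O(1)$.

As vectors $a$, take the tests and the vectors $N_j^{1/2}1_S$ for all shores and coarse shores $S$. The latter have squared norm at most $2|\delta(S)|$. They are orthogonal to $v_i$ unless $S$ meets the support of $d_i^j$. By Lemma 1b), we may give them $w_a=\tilde O(|\delta(S)|/\lambda)$, with $\lambda=k$ and $\lambda=\Omega(k^{1.4})$ respectively. Adding $O(\ln k)$ to every $w_a$ gives the required condition. The resulting bound on shores is $\tilde O(|\delta(S)|/\sqrt{k\lambda})$.

b) By approximation, we may assume that $z$ is dyadic. Remove its bits, starting with the least significant one. At bit $2^{-s}$, pair up within each block the entries that have this bit set. Shift each pair by $\pm(2^{-s},-2^{-s})$, with signs from a). We include $|\tau|$ as a test for every $\tau$.

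Let $M$ be the largest value of $\langle|\tau|,z\rangle$ during the process. The test induced on the pairs has squared norm at most $2^{s+1}M$. So the total error is $\tilde O(\sqrt{Mw_\tau})$. Applied to $|\tau|$, this bounds $M$ by twice its initial value plus $\tilde O(w_\tau)$. The errors in the vectors $d$ form a geometric series. ∎

From now on, *rounding* means applying Lemma 5b), with dummy indices if no block sums are prescribed. We include the local tests and bond tests for all quantities that we estimate afterwards. Two cases recur:

- Edge weights with average at most $\gamma\ge1/k$ on a bond $F$ keep their total up to $\tilde O(\sqrt{\gamma/k}\,|F|)$.
- For vertex weights, the test $\partial F/k$ of a bond $F$ of $J'$ has error $\tilde O(p^{-0.4}|F|/k)$.

## 4 Splitting Expanders into Factors

**Lemma 6.** *There is an absolute constant $c_0$ with the following property. Let $\gamma\ge(\ln k)^{c_0}/k$. Let $H_1,H_2,\dots$ be $k^{O(1)}$ good subgraphs of one graph. Let $y^j\ge\gamma$ be weights on $E(H_j)$ such that $\partial y^j$ is integral with even sum and $\sum_{j:e\in H_j}(y^j_e+\gamma)\le1$ for all $e$. Then there are disjoint sets $F_j\subseteq E(H_j)$ with $\partial F_j=\partial y^j$. Moreover, $F_j^-\subseteq F_j\subseteq F_j^+$, where the sets $F_j^\pm$ arise by jointly rounding the weights $y^j\pm\gamma$ with any given tame family.*

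*Proof.* Round so that each edge lies in at most one of the sets $F_j^-$ and $R_j$, which have weights $y^j-\gamma$ and $2\gamma$. Then $R_j$ contains at least a $\gamma$ fraction of every cut of $H_j$.

The vector $d=\partial(y^j-F_j^--R_j/2)$ is admissible and balanced, so $\|d\|_{R_j}=\tilde O(1/(\gamma k))\le1/4$. Hence some weights in $[1/4,3/4]$ on $R_j$ have degree vector $\partial y^j-\partial F_j^-$. Apply Fact 2 and put $F_j^+=F_j^-\cup R_j$. ∎

Let $q$ be the power of two with $k^{0.01}/2<q\le k^{0.01}$, and put $\rho=(\ln k)^{-3c_0}$. The next lemma provides sparse vertex sets that induce expanders with evenly spread fractional perfect matchings.

**Lemma 7.** *Let $B\subseteq H$ be strong graphs, where $B$ is bipartite and every vertex of $H$ has $\Omega(k)$ neighbors in $V(B)$. Let $D_1,\dots,D_q\subseteq V(B)$ be $\tilde O(1/q)$-thin in both graphs, with each vertex in $\tilde O(1)$ of them. Let $z_0:V(B)\to[0,k^{-1/2}]$ have integral charge. Then there are sets $Z_j$ with $D_j\subseteq Z_j\subseteq V(B)$ and the following properties.*

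*a) $Z_j$ is $O(\rho)$-thin in $H$, and every vertex of $H$ has $\Omega(\rho k)$ neighbors in $Z_j$. The graph $B[Z_j]$ has degrees $\Theta(\rho k)$ and contains an $O(\rho^2)$ fraction of each coarse bond of $H$. Each vertex lies in $O(\rho q)$ sets $Z_j$, and each edge in $O(\rho^2q)$ graphs $B[Z_j]$.*

*b) Let $D\subseteq D_j$ be $\tilde O(k^{-0.2})$-thin in $B$, and let $1_D-z_0$ be admissible and balanced in $B$. Then $B[Z_j\setminus D]$ is $\tilde O(q)$-faithful in $B$ and has a fractional perfect matching with all weights $\Theta(1/(\rho k))$.*

*Proof.* By rounding, choose disjoint $O(1/q)$-thin sets $C_j\subseteq V(B)\setminus D_j$ such that each vertex of $B$ has $\Theta(k/q)$ $B$-neighbors in $C_j$. The graph $B-D_j$ is an expander by Lemmas 3 and 4. Apply Lemma 2 to it and $C_j$, and call the bonds of the resulting quotients *special*.

*The weights.* Put $A_j=C_j\cup D_j$. We define weights $y$ on $B$ and put $z=z_0+\partial y$.

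- Edges avoiding $A_j$ get weight $\rho'/k$, where $\rho'\in[\rho,2\rho]$.
- Edges inside $A_j$ get weight $1/(\rho k)$.
- The remaining edges at each $v\in A_j$ get equal weights, chosen so that $z(v)=1$.

Then $z=\Theta(\rho)$ outside $A_j$, and $y'_{uv}:=y_{uv}/(z(u)z(v))=\Theta(1/(\rho k))$ on all edges. The sums of $z$ over the two sides differ by an integer. We choose $\rho'$ so that both sums are integers.

*The rounding.* Round $z$ to $Z_j$, preserving these sums, for all $j$ together. We do this first on one side and then on the other. In each stage, a sum of the form $\sum g_{uv}1_{Z_j}(u)1_{Z_j}(v)/(z(u)z(v))$ is linear in the variables being rounded. So we can test it on stars and bonds, and in the same way we can test how many sets $Z_j$ contain a given edge. We obtain a), together with the following:

1. The vector $1_{Z_j}-z$ is balanced.
2. On $B[Z_j]$, the weights $y'$ have degree $1\pm\tilde O(k^{-1/2})$ at every vertex.
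3. With $y'$ restricted to $B[Z_j]$, we have $\|\partial(y-y')\|_{\rm co}=\tilde O(k^{-1.2})$.
4. The graph $B[Z_j]$ contains an $\Omega(\rho^2)$ fraction of each special bond.

*Faithfulness.* Put $X=Z_j\setminus D_j$. Let $S\subseteq X$ have a cut of size $m$ in $B[X]$. Some map $\pi$ separates only $O(qm/k)$ vertices of $X$ from their images. So $\pi^{-1}(S)$ has a cut of size $O(qm)$ in $B[X]$. By item 4, its cut in $B-D_j$ has size $\tilde O(qm)$. Reset this set to $S$ on $X$, and extend it over $D_j$ as in Lemma 3. The cut remains $\tilde O(qm)$.

For $S\subseteq Z_j\setminus D$, extend $S\cap X$ in this way and then reset the result to $S$ on $D_j\setminus D$. Each vertex that changes has $\Omega(\rho k)$ edges to $X$, and each of these lies in one of the two cuts. So the cut grows by a factor $\tilde O(1)$.

*The fractional matching.* Restrict $y'$ to $B[Z_j\setminus D]$. The error
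$$d=1_{Z_j\setminus D}-\partial y'=(1_{Z_j}-z)-(1_D-z_0)+\partial(y-y')$$
is admissible. Since $D$ is thin, items 1–3 give $\|d\|_\infty=\tilde O(k^{-0.2})$ and $\|d\|_{\rm co}=\tilde O(k^{-1.2})$. By (2) and faithfulness, $d$ is corrected by changing each weight by $\tilde O(qk^{-1.2})=o(1/(\rho k))$. ∎

**Lemma 8.** *Let $H$ be strong and $\zeta=O(\sqrt\rho)$. Let $b_1,\dots,b_q$ be admissible integer vectors with even sums, with $\sum b_j=\partial H$ and $\|b_j-\partial H/q\|_H\le\zeta/q$. Let $Z_j$ be $\zeta$-thin sets, with each vertex in at most $\zeta q$ of them. Let $B_j$ be disjoint edge sets such that*

- *$\partial B_j=b_j$ on $Z_j$, and $\partial B_j\le\zeta k/q$ elsewhere;*
- *$B_j$ contains at most a $\zeta/q$ fraction of each coarse bond;*
- *$\bigcup B_j$ contains at most a $\zeta$ fraction of each cut.*

*Then $H$ can be partitioned into sets $F_j\supseteq B_j$ with $\partial F_j=b_j$.*

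*Proof.* Let $H'=H-\bigcup B_j$, and let $E_j$ be the set of edges of $H$ that meet $Z_j$. By Lemma 3, all graphs $H'-Z_i-Z_j$ are 2-faithful. All norms below refer to $H$.

*A fractional solution.* Spread the unit weight of each edge $e$ of $H'$ evenly over the indices $j$ with $e\notin E_j$. The resulting positive weights $y_0^j$ equal $(1+O(\zeta))/q$. The errors $d_j=b_j-\partial B_j-\partial y_0^j$ sum to zero, and $d_j$ vanishes on $Z_j$. Up to terms of norm $O(\zeta/q)$, the error $d_j$ equals $\partial E_j/q-\partial B_j$. By (2), this vector also has norm $O(\zeta/q)$.

Suppose that the current errors have norm at most $\beta$. Choose $f^j$ on $H'-Z_j$ with $\partial f^j=d_j$ and $|f^j|\le2\beta$. Then $f=\sum f^j$ satisfies $\partial f=0$ and $|f|\le2q\beta$. Add $f^j-fy_0^j$ to the weights for $j$. This preserves the total weight on every edge and leaves the error $\partial(f\cdot(y_0^j-1/q))$.

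The edges outside $E_j$ contribute $O(\zeta\beta)$ to the norm of this error. The contribution of $E_j$ vanishes on $Z_j$ because $\partial f=0$. By thinness and (2), it also has norm $O(\zeta\beta)$. Iterating, we converge to weights $y^j=(1\pm O(\zeta))/q$ on $H'-Z_j$ that have no error and sum to 1 on each edge.

*The edges at $Z_1$.* Round these weights on the edges meeting $Z_1$, so that each such edge gets a label $j$. At the same time, mark edges at rate $k^{-1/2}$. Each label has an error of norm $\tilde O(1/k)$, and hence an error $\tilde O(1)$ at each vertex.

At each $z\in Z_1$, move marked edges from labels $i$ in surplus to labels $j$ in deficit, using edges whose other end lies outside $Z_1\cup Z_j$. We need $\tilde O(q)$ such moves, and $\Omega(\sqrt k/q)$ edges are available for each pair $i,j$. The marked edges form an $O(k^{-1/2})$ fraction of every cut. So the error of each $j\ne1$ now vanishes on $Z_1\cup Z_j$ and has norm $O(k^{-1/2})$.

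*The other edges.* Correct $y^j$ on $H'-Z_1-Z_j$ by $O(k^{-1/2})$. These graphs are good by Lemma 4. On each of their edges, the weights for $j\ne1$ sum to at most $1-1/(2q)$. Apply Lemma 6 to all $j\ne1$ with $\gamma=q^{-3}$, and give the remaining edges to $F_1$. ∎

## 5 Extending Partial Colorings

Consider an instance with $r\ge r_0$ colors. The *volume* of a union $S$ of cells is $x(S)=\deg(S)/r$. In this instance, a *node* is an independent cell whose vertices have degree at most $\eta r/2$. A cell is *heavy* if it is a full vertex or a node of volume at least $K$.

**Definition 4.** A *piece* consists of a union $U$ of heavy cells, a set $Y$ of further full vertices, and disjoint edge sets $H,R$ inside $P=U\cup Y$ such that the following hold.

- **(P1)** Every edge of $H$ meets $U$. Each vertex of $Y$ has at least $\eta r/2$ edges in $H$. Each vertex of $U$ has at most $2\eta r$ edges outside $H$. The maximum degree of $R$ is at most $3\mu r$.
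- **(P2)** For each $uv\in H$, the vertices $u$ and $v$ together have at most $(1-\varepsilon/2)r$ edge ends outside $H\cup R$.
- **(P3)** With its nodes contracted, $H[U]$ is an $(r,\alpha_0,0.98,r\sqrt K)$-expander with weights $x$ and some measure $\kappa$.
- **(P4)** Either $H$ is bipartite and $U$ has no node, or there is no sparse bipartition.

A *sparse bipartition* is a pair $(D,T)$ with $|D|\le\kappa(U)/4$ and $\kappa(T\cap U)>\kappa(U)/2$, where $T\subseteq P$ consists of full vertices and is a union of bipartite components of $H-D$.

**Theorem 2.** *Merging the set $U$ of a piece and deleting the edges of $H[U]$ yields an equivalent instance.*

### 5.1 Halving the Number of Colors

For a patch, let $H^\circ$ arise from $H$ by contracting each node and attaching some *virtual loops* to it. A vector on $P$ is mapped to $H^\circ$ by summing over each node. If $H^\circ$ is bipartite, then there are no nodes, and every $h_c$ has even charge.

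**Lemma 9.** *Let $H^\circ$ be good, and let $A$ be a set of at least two colors with $h_A$ admissible. By flips within $A$, we can make every $h_c-h_A/|A|$, $c\in A$, admissible and balanced.*

*Suppose further that each vertex has at most $b$ edges with colors in $A$. Let functions $\tau$ on $P\times A$ be given with $|\tau(v,c)|\le\bar\tau(v)$, where the $\bar\tau$ form a tame family. Then we can also ensure*
$$\Big|\sum_{v,c}\tau(v,c)\big(h_c(v)-h_A(v)/|A|\big)\Big|=\tilde O\Big(\sqrt{b\,w_{\bar\tau}\|\bar\tau\|_1}\Big).$$

*Proof.* Assume first that $H^\circ$ is bipartite. Each $ab$-chain contributes $0$ or $\pm2$ to the charge of $h_a-h_b$. If $h_a$ has positive and $h_b$ has negative charge, then flipping a suitable chain moves both charges toward zero by 2. So we can make all charges zero. From then on, we flip chains with contributions $2$ and $-2$ only in pairs. In both the bipartite and the non-bipartite case, the independent choices are thus *blocks* with at most four ends.

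A *round* takes a matching of the colors and chooses a flip for every block of every matched pair. It replaces the matrix $h=(h_c(v))$ by $hM+\sum_i\xi_ie_i$. Here $M$ averages matched colors, the $\xi_i$ are free signs, and $e_i$ has $O(1)$ nonzero entries and zero row sums.

A random maximum matching at least halves the expected squared norm of a zero-sum vector. So some sequence of $O(\ln k)$ matchings contracts all zero-sum vectors by a factor $k$ in the Euclidean norm, and hence by a factor at least 2 in the $\ell_1$-norm. Repeat this sequence so often that the image of the initial $h$ is negligibly close to its row averages.

In each round, choose the signs by Lemma 5a) for the vectors $e_i$ multiplied by all later averaging matrices. Each vertex is an end of at most $b$ chains in a round. So the test induced by $\tau$ has squared norm $O(b\|\bar\tau\|_1)$. The contributions decay geometrically with the number of repetitions still to come. ∎

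Flips may recolor the edges of $R$ in an uncontrolled way. The next lemma nevertheless divides these edges evenly.

**Lemma 10.** *Let $H^\circ$ be good, and let $A$ be a set of $t\ge k^{0.98}$ colors with $h_A$ admissible. Let $R$ be a set of edges inside $P$ that are colored from $A$. Assume that $R$ has maximum degree at most $4\mu t$, and that its endpoints miss at least $\eta t/3$ colors of $A$.*

*After recoloring within $A$, we can split $A$ into sets $A_1,A_2$ of sizes $\lfloor t/2\rfloor,\lceil t/2\rceil$ and find sets $R_i\subseteq R$ colored from $A_i$ with the following properties. The vector $h_{A_i}-|A_i|h_A/t$ is admissible and balanced. At every vertex, $h_{A_i}=h_A/2\pm\tilde O(\sqrt t)$ and $\partial R_i=\partial R/2\pm\tilde O(\sqrt t)$.*

*Proof.* Form $s=\lfloor t/2\rfloor$ pairs of colors $(c,c')$, with $c\in A_1$ and $c'\in A'$. If $t$ is odd, one color $c^*$ is left over. Assume that $R\neq\emptyset$; otherwise we skip the parts about $R$.

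Apply Lemma 9 to $A$. For each $v$, test $v$ itself, and test all products $N\times C$, where $N$ is a set of $R$-neighbors of $v$ and $C\subseteq A_1$. There are at most $4^t$ products for each $v$, so $w=2t$ suffices. Then apply Lemma 9 to $A'$, with the same tests weighted by the now fixed values $h_c(u)$.

Let $F(u)$ be the set of pairs whose two colors are missing at $u$. For every endpoint $v$ of $R$, we obtain $|F(v)|\ge\eta^2s/20$ and
$$\sum_{u\in N}|F(u)\cap C|\ge\eta^2|N||C|/12-\tilde O(t^{1.5}).$$
Taking $C=F(v)$ shows that $|F(u)\cap F(v)|\ge\eta^4s/400>8\mu t$ for all but $\tilde O(\sqrt t)$ $R$-neighbors $u$ of $v$.

Drop the exceptional edges and the edges of color $c^*$ from $R$. Greedily give each remaining edge a pair in $F(u)\cap F(v)$, with different pairs for adjacent edges, and recolor it from that pair. Each edge of $R$ is now a chain by itself.

Perform one last round on the pairs $(c,c')$. By Lemma 5a), we can make $h_{A_1}-h_{A'}$ balanced and split the missing colors and the edges of $R$ at each vertex evenly.

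In the bipartite case, $h_{A_1}+h_{A'}$ has charge zero. So the charge of $h_{A_1}-h_{A'}$ is divisible by 4, and an even number of chains contribute $\pm2$. We tie these chains in pairs whose contributions cancel, which makes the difference admissible. Finally, $h_{c^*}-h_A/t$ is still balanced. Let $A_2=A\setminus A_1$. ∎

**Lemma 11.** *Consider a patch with $k$ colors in which $H^\circ$ is good. Suppose that every node has $\Omega(kx)$ virtual loops and vertices of degree at most $\eta k$. Let $R$ be as in Lemma 10 for the set of all colors. Then the edges and colors can be divided between two patches on $P$, with $k_1=\lfloor k/2\rfloor$ and $k_2=\lceil k/2\rceil$ colors. The given patch is solvable if both are. In patch $i$, the following quantities are multiplied by $k_i/k$:*

- *all cuts of $H^\circ$ and of one given expander subgraph, and the numbers of loops, with relative error $\tilde O(k^{-1/2})$;*
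- *the number of colored edges at each cell of $P$, with additive error $\tilde O(x)$;*
- *$|L(v)|$ and the degrees in $H$ and $R$, with additive error $\tilde O(\sqrt k)$.*

*Proof.* Apply Lemma 10. The second item follows by applying the norm bound to a single vertex of the cover.

Prescribe the degree $f(v)=h_{A_1}(v)$ at each full vertex. At a node $Q$, prescribe an integer $f(Q)$ within 1 of $(k_1/k)\deg_{H^\circ}(Q)$. Choose its parity so that, together with the edges colored from $A_1$, the node gets degree $k_1\mathrm{par}(Q)$ modulo 2. The parity condition on $P$ makes $\sum f$ even.

The loops absorb an error $\tilde O(x)$ at each node. Hence $f=\partial y$ for weights $y=k_1/k\pm\tilde O(1/k)$. Apply Lemma 6 with $\gamma=k^{-1/2}$. The first patch consists of the resulting factor and the edges colored from $A_1$. The second patch consists of the rest. ∎

### 5.2 Bipartite Patches with Few Colored Edges

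**Proposition 1.** *Consider a patch with $k\ge1/\eta$ colors in which all vertices of $P$ are full and have at most $5\eta k$ colored edges. If $H$ is a bipartite plain $(k,1/4,0.94,k^{12})$-expander, then the patch is solvable.*

*Proof.* All hidden constants in this proof are absolute, so we may assume that $1/\eta$ is large enough.

Apply Lemma 11 with $R=\emptyset$ until $1/\eta\le k<2/\eta$, scaling $\kappa$ along with the cuts. The errors are summable. So it suffices to treat a patch in which $H$ is strong and every vertex has $\tilde O(1)$ colored edges.

Let $D_c$ be the set of vertices of $P$ covered by color $c$, and let $z_0$ be the average of the vectors $1_{D_c}$. Split the colors into $q$ groups $A_j$ of nearly equal size, and put $D'_j=\bigcup_{c\in A_j}D_c$. By Lemma 9, we may assume the following:

- Each $1_{D_c}-z_0$ is admissible and balanced.
- Each $D_c$ is $\tilde O(k^{-0.2})$-thin.
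- Each $D'_j$ is $\tilde O(1/q)$-thin.

By (2), the vectors $b_j=h_{A_j}$ satisfy $\|b_j-\partial H/q\|_H=\tilde O(k^{-0.2}/q)$.

Apply Lemma 7 with $B=H$ and the sets $D'_j$. For $c\in A_j$, the graph $H_c=H[Z_j\setminus D_c]$ is good with degree parameter $\Theta(\rho k)$, by Lemma 4. Multiply its fractional perfect matching by $s=\lceil\rho^{-1/2}\rceil$. The total weight on an edge is
$$O\big(\rho^2q\cdot(k/q)\cdot s/(\rho k)\big)=O(\sqrt\rho).$$
Apply Lemma 6 with $\gamma$ equal to half the least weight. It gives disjoint $s$-regular spanning subgraphs of the $H_c$. Choose a perfect matching in each, and color it $c$.

Let $B_j$ be the union of these matchings for $c\in A_j$. Then $\partial B_j=b_j$ on $Z_j$. The bond tests in Lemma 6 and Lemma 7a) give the remaining hypotheses of Lemma 8.

In the resulting partition, $F_j\setminus B_j$ is an $|A_j|$-regular bipartite graph on $P\setminus Z_j$. All colors of $A_j$ are missing on this set. König's theorem completes the coloring. ∎

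### 5.3 General Pieces

**Lemma 12.** *Consider a patch with a large number $t$ of colors in which all vertices of $P$ are full. Let $W\subseteq H$ have vertex set $Z$ and minimum degree at least $0.9t$. Suppose that every vertex of $P\setminus Z$ has at least $t^{0.99}$ edges of $H$ to $Z$. Suppose also that, for each $uv\in H$, the vertices $u,v$ together have at most $(1-\varepsilon/4)t$ edges leaving $P$. Then there is a patch in which only $W$ is uncolored.*

*Proof.* Take a patch that leaves $W$ uncolored and colors as many other edges of $H$ as possible. Each vertex of $Z$ misses at least $0.9t$ colors.

A vertex $p\in P\setminus Z$ has at most one uncolored edge to $Z$. Otherwise, two such neighbors miss a common color. At most one flip makes this color missing at $p$, and it affects at most one of them, so we could color another edge.

Suppose that $uv\in H\setminus W$ is uncolored. Take $a\in L(u)$ and $b\in L(v)$; these colors differ. Choose $\lceil t^{0.1}\rceil$ *candidates*, which are colors other than $a,b$ that occur on no edge leaving $P$ at $u$ or $v$.

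*Preparing the candidates.* Suppose that a candidate $c$ occurs on an edge from $u$ or $v$ to a vertex $p\notin Z$. We make $c$ missing at $\lceil t^{0.98}\rceil$ *targets* in $Z\setminus\{u,v\}$ that are joined to $p$ by colored edges. The targets for $u$ and for $v$ will be disjoint.

For this purpose, choose a non-candidate $c'$ that is missing at half of the colored $Z$-neighbors of each of the at most two vertices $p$. Choose the targets among these neighbors so that no two lie on the same $cc'$-chain and none lies on a chain through $u$ or $v$. Flip their chains as needed. This affects neither $u$ nor $v$, nor the edges of any other candidate color.

*Usable colors.* For $z\in\{u,v\}$ and a candidate $c$, call a color $d$ *usable* in each of three cases.

1. The color $c$ is missing at $z$.
2. The $c$-edge at $z$ ends in a vertex $p\in Z$ that misses $d$. We call $p$ the *terminal*.
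3. The $c$-edge at $z$ ends in a vertex $p\notin Z$ whose $d$-edge leads to a target. We call this target the *terminal*.

At least $t^{0.98}$ colors are usable for each $z$ and $c$. By averaging, there are distinct non-candidates $d,d',e,e'$, different from $a$ and $b$, such that for $t^{0.05}$ candidates the following holds. The color $d$ is usable at $v$ and its terminal, if any, misses $e$. The color $d'$ is usable at $u$ and its terminal, if any, misses $e'$. On each side, different candidates have different terminals.

*Freeing a candidate.* Make $e$ missing at $v$ by a $be$-flip, and then make $d$ missing at $v$ by an $ed$-flip. The first flip affects at most one terminal. The second can contain the edge to a terminal missing $e$ only by ending there. So at most two candidates are spoiled. Do the same at $u$ with $a,e',d'$.

For a surviving candidate $c$, the $cd$-chain at $v$ and the $cd'$-chain at $u$ have at most two edges each and are vertex-disjoint. Flip them and color $uv$ with $c$. This contradicts maximality. ∎

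**Proposition 2.** *Consider a patch with $k\ge k_0$ colors in which all vertices of $P=U\cup Y$ are full. Suppose that $H$ is good and $H[U]$ is an expander, both plain, with $\theta=0.96$, $\Gamma\ge k^{20}$, and $\alpha$ depending only on $\alpha_0$ and $\eta$. Suppose that (P1) and (P2) hold with $k$ in place of $r$, up to an additive error $\varepsilon k/10$. Then the patch is solvable.*

*Proof.* Put $t=k/q$. Apply Lemma 10 for $\log_2q$ levels. We obtain color groups $A_j$ and vectors $b_j=h_{A_j}$ with $\|b_j-\partial H/q\|_H=\tilde O(1/k)$. At each vertex, every group receives a $1/q$ share of the missing colors and of $R$, up to $o(t)$.

Let $B$ be a maximum cut of $H[U]$. It contains at least half of every cut of $H[U]$, so it is strong. Apply Lemma 7 with $D_j=\emptyset$ and $z_0=0$. Multiply the fractional perfect matchings by $s=\lfloor(1-4\eta)t\rfloor$. The weights are $\Theta(1/(\rho q))$, and their total on each edge is $O(\rho)$.

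Lemma 6 gives disjoint $s$-regular graphs $W_j$ on $Z_j$, where $W_j$ contains an $\Omega(1/(\rho q))$ fraction of every cut of $B[Z_j]$. Thus $W_j$ is $\tilde O(q^2)$-faithful in $B$. By Lemma 4, it has the expansion required in Proposition 1. Local tests also ensure that $\bigcup W_i$ contains only an $O(\rho)$ fraction of the edges from any vertex to any $Z_j$.

Distribute the other edges of $H$ evenly over $q$ classes by rounding. Each $w\in Z_j$ has at least $t/2$ edges of class $j$ that leave $Z_j$. Select exactly $b_j(w)-s\in[\eta t,5\eta t]$ of them by another rounding. Every vertex of $P\setminus Z_j$ then receives $\Theta(\rho t)$ selected edges.

Let $B_j$ consist of $W_j$ and these edges. By Lemma 7a) and the bond tests, $B_j$ contains an $O(\rho/q)$ fraction of each coarse bond, and $\bigcup B_j$ contains an $O(\rho)$ fraction of each cut. So Lemma 8 partitions $H$ into sets $F_j\supseteq B_j$ with $\partial F_j=b_j$.

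The set $F_j$ and the edges colored from $A_j$ form a patch with $|A_j|$ colors. It satisfies the hypotheses of Lemma 12, because (P2) is inherited by each group. So we may assume that only $W_j$ is uncolored. The vertices of $P\setminus Z_j$ now see all colors, and we have a patch on $Z_j$. It is solvable by Proposition 1. ∎

*Proof of Theorem 2.* A solution of the given instance restricts to a solution of the new one. Conversely, take a solution of the new instance and uncolor all of $H$. This is a patch. Give each node $Q$ exactly $rx(Q)$ virtual loops, and put $\kappa=0$ on $Y$. The weights $x$ stay fixed from now on.

**Claim 1.** *The graph $H^\circ$ is good with $\theta=0.98$ and $\Gamma=r\sqrt K/8$.*

*Proof.* By (P1), every set $S$ satisfies $|S\cap Y|=O(x(S\cap U)+|\delta(S)|/r)$. So $H^\circ$ is an expander by (P3). This suffices if $H^\circ$ is bipartite.

Otherwise, let $S$ be a set in the double cover with a cut of size $f$. Let $V_i$ be the set of vertices with exactly $i$ copies in $S$. Then $f\ge|\delta(V_0)|$ and $f\ge|\delta(V_2)|$. The first inequality gives (E2).

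We show (E1) for the measure $\kappa/8$, and may assume $f<\kappa(U)/8$. By (E1) for $H^\circ$, each of $V_0,V_2$ either has measure at most $f$ or has a complement of measure at most $f$. In the second case, we are done.

So assume that both sets have measure at most $f$. The cut accounts for the edges leaving $V_1$, for the edges inside $V_1$ whose chosen copies lie on the same side, and for the loops in $V_1$. A node has at least as many loops as real edges, and its measure is at most its number of loops. Deleting at most $f$ edges therefore turns the full vertices of $V_1$ into a sparse bipartition. This contradicts (P4). ◊

Apply Lemma 11 until $k_0\le k<2k_0$, preserving the cuts of $H^\circ$ and of $H^\circ[U]$. The errors sum to $\tilde O(k_0^{-1/2})$ relative to the number of colors. So each resulting patch keeps (P1) and (P2) up to $\varepsilon k/10$, and has $\Gamma=\Omega(k\sqrt K)$. Each node $Q$ has at most $2kx(Q)$ edges, and its vertices have degree at most $\eta k$.

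It remains to remove the nodes. Add or delete isolated vertices so that $Q$ has $k^3x(Q)+O(1)$ vertices and $|Q|\equiv\mathrm{par}(Q)$. Put on $Q$ a simple $2\lfloor k/8\rfloor$-regular graph whose nontrivial eigenvalues have absolute value $O(\sqrt k)$. Such a graph exists by Friedman's theorem [9], since $K$ is large.

Then add edges inside $Q$ until all degrees equal $k$. The total deficit is even, and the graph can be kept simple. Indeed, if the greedy process stops with deficits at $u$ and $v$, possibly equal, we replace a distant greedily added edge $ab$ by $ua$ and $vb$.

All new edges join $H$, and all vertices of $Q$ become full. In a solution of the new instance, each color covers $|Q|$ vertices of $Q$, and an even number of them by new edges. So it restricts to a solution of the old instance.

Spread $\kappa(Q)$ evenly over $Q$. Given a set $S$ in the cover of the new $H$, or in the new $H[U]$, move all vertices over each $Q$ to their majority side. By the eigenvalue bound, this moves $O(|\delta(S)|/k)$ vertices. The resulting set $S'$ has a cut of size $O(|\delta(S)|)$ and measure at most $2\kappa(S)$. Also $|S'|^{0.96}\le x(S')^{0.98}$, since nodes have volume at least $K$.

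Hence (E1) and (E2) hold with $\theta=0.96$ after scaling $\kappa$ by a constant, and $\Gamma\ge k^{20}$ since $K$ is large. Proposition 2 completes the proof. ∎

## 6 The Algorithm

By Vizing's theorem, we may assume that the number of colors is the maximum degree $r<n$. If $r<r_0$, exhaustive search takes $2^{O(n)}$ time.

Otherwise, attach pendant edges until all $n$ vertices are full, and put the new leaves into one node of parity $n$ modulo 2. This instance has a solution if and only if the input is a yes-instance. It has total volume at most $2n$. There will always be $O(n)$ cells, so we can afford to enumerate sets of cells.

Put $\ell=\ln r$. For a union $S$ of cells, let $m(S)$ be $x(S)/r$ plus the number of nodes in $S$. A union $U$ of heavy cells is *large* if $m(U)\ge2\ell^2$, and *small* otherwise. On $U$ we use the measure
$$\kappa(S)=\frac{r\,m(S)}{\ell}\ \text{ if $U$ is large},\qquad\kappa(S)=\frac{\alpha_0r\,x(S)}{x(U)^{0.02}}\ \text{ if $U$ is small.}$$

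Given an edge set $H$, split $U$ into nonempty unions of cells $S$ and $U\setminus S$, with $f$ edges of $H$ between them. This is a *sparse cut* if one of the following holds.

- **(C1)** $U$ is large and $f<\min\{\kappa(S),\kappa(U\setminus S)\}$.
- **(C2)** $f<\alpha_0r\,x(S)^{0.98}$, where $m(S)\le\ell^2$ if $U$ is large, and $x(S)\le x(U)/2$ if $U$ is small.

If $U$ has at least two cells and no sparse cut, then (P3) holds. In that case, $U$ contains a node or at least $\alpha_0r$ full vertices.

### 6.1 Reducing Small Sets

**Lemma 13.** *Let $S$ be a small union of heavy cells with $|\delta(S)|<\eta r\,x(S)^{0.99}/100$. In $2^{O(n)}$ time we can find a piece with $U\subseteq S$ and $Y=R=\emptyset$ that has at least two cells, and in which each vertex has at most $\eta r/2$ edges outside $H$.*

*Proof.* Start with $U=S$ and all edges inside $S$ as $H$. We shrink both, and *drop* some full vertices on the way.

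Let $\beta$ be the total weight of the edge ends in $U$ that do not belong to $H$. Such an end has weight $\eta/16$ if its edge leads to a dropped vertex, and weight 1 otherwise. We maintain $\beta\le c\,r\,x(U)^{0.99}$, where $c=\eta/100$ before Step 3 and $c=\eta/25$ afterwards. A single cell cannot satisfy this bound. Repeat the following steps.

1. If a full vertex has at least $\eta r/4$ ends of weight 1, drop it. Then $\beta$ falls by at least $\eta r/8$, and the bound falls by at most $cr$.
2. If there is a sparse cut with sides of volumes $x_1\le x_2$, keep one side. The two values of $\beta$ sum to $\beta+2f$, and $x_1^{0.99}+x_2^{0.99}\ge(x_1+x_2)^{0.99}+x_1^{0.99}/100$. So one side satisfies the bound. Take the first side if it does. Otherwise, take the second, in which case $\beta$ does not increase.
3. If (P4) fails because of $(D,T)$, pass to $T$ and delete $D$ from $H$. This happens at most once.

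Apart from Step 3, $\beta$ increases only when the volume halves. So its total increase is $O(r\,x(S)^{0.99})$. Hence only $O((r\ell^2)^{0.99})<\eta r/4$ vertices are dropped. As the graph is simple, the final sets form the required piece. ∎

**Rule 1.** *If a set $S$ as in Lemma 13 exists, merge the set $U$ of the resulting piece into a node and delete all edges inside it.*

The rule is safe by Theorem 2. The deleted edges outside $H$ join vertices of degree at most $\eta r/2$ and can be colored greedily. Each application reduces the number of cells, and the number of nodes stays $O(n/r)$. After exhaustive application, every small union $S$ of heavy cells satisfies
$$|\delta(S)|\ge\eta r\,x(S)^{0.99}/100.\tag{3}$$

### 6.2 A Decomposition of Small Cost

For a vertex $v$ and $0\le d\le\deg v$, put $\psi_v(d)=d\ln(e\deg(v)/d)$, with $\psi_v(0)=0$. This function is increasing and subadditive. It satisfies
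$$d\le\psi_v(d)\le\min\{\deg v,(1+\ell)d\},\qquad\binom{\deg v}{d}\le e^{\psi_v(d)}.$$
By concavity, $f$ edge ends in a set $S$ have total $\psi$-value at most $f\ln(er\,x(S)/f)$.

We build a tree of *states* $(U,Y,A,R_1)$. Here $U$ is a union of heavy cells, $Y$ is a set of further full vertices, $A$ is a set of edges meeting $U$, and $R_1\subseteq A$ consists of edges between $Y$ and $U$. Let $H$ be the set of edges of $A\setminus R_1$ inside $U\cup Y$.

For $u\in U$, let $b(u)$ count the edges at $u$ outside $H\cup R_1$. Call $u$ *high* if $b(u)\ge(\eta-\varepsilon)r$. Let $\beta$ count the edge ends in $U$ that do not belong to $H[U]$. Define
$$\omega=\sum_{v\notin U}\psi_v(\partial A(v))+\sum_{v\in U}\psi_v(\deg v-\partial A(v)),\qquad g(b)=\min\Big\{b,\frac{b+(\eta-\varepsilon)r}2\Big\},$$
$$\Phi=\sum_{u\in U}g(b(u))+\big(\eta r|Y|-\mu|E(G[Y])|\big)+\frac\varepsilon2(\omega+\beta)+10r\,m(U).$$
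All four terms of $\Phi$ are nonnegative.

At the root, $U$ consists of all heavy cells, $A$ consists of all edges meeting $U$, and $Y=R_1=\emptyset$. The other edges form a *leaf*. The cells outside $U$ have total degree $O(n)$, so $\Phi=O(n)$.

While $U$ has at least two cells, apply any applicable step below. We always restrict $R_1$ to the current edges of $A$ between $Y$ and $U$.

1. Move a full vertex from $U$ to $Y$, or remove a vertex from $Y$, provided that $\Phi$ does not increase. Edges of $A$ that no longer meet $U$ form a leaf.
2. If $y\in Y$ has fewer than $8\varepsilon r$ edges in $R_1$ and has an $H$-edge to a high vertex, add this edge to $R_1$.
3. For a sparse cut, create two children with sets $S$ and $U\setminus S$ and with the same $Y$. The edges of $A$ that meet $U\setminus S$ go to the second child, and the others go to the first.
4. If (P4) fails because of $(D,T)$, remove $D$ from $A$ as a leaf. Then split $U$ into $U\cap T$ and $U\setminus T$ as in Step 3.

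The tree has polynomial size and can be computed in $2^{O(n)}$ time. Along every path, $H$ only shrinks and the values $b(u)$ only grow.

**Lemma 14.** *Every state has $\Phi=O(n)$.*

*Proof.* Steps 1 and 2 do not increase $\Phi$.

In Step 3, let $\Psi$ be the total $\psi$-value of the ends in $S$ of the $f$ cut edges. Each child gains at most $2\Psi$ and loses the terms of the other side. Under (C1), we have $2\Psi\le2(1+\ell)f$. This is less than $10r$ times the $m$-value of either side, so $\Phi$ does not increase.

Under (C2), we have $2\Psi\le\sqrt{\alpha_0}\,r\,x(S)^{0.985}$. By (3), the set $S$ contributes at least $\eta r\,x(S)^{0.99}/200$ to $\beta$. As $\alpha_0$ is small, $\Phi$ does not increase for the child $U\setminus S$. For the child $S$, it grows by a factor of at most $1+x(S)^{-0.005}$. After the first such growth on a path, $U$ is small, and every further one halves the volume. So the product of these factors is bounded.

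In Step 4, removing $D$ adds at most twice the $\psi$-value of its ends in $U$. This is at most $2r\,m(U)$ if $U$ is large. If $U$ is small, it is at most $x(U)^{-0.005}\Phi$ by (3).

For the child $U\setminus T$, the increase is paid for by the term $10r\,m(U\cap T)$ in the large case, and comes with a halving of the volume in the small case. For the child $U\cap T$, the value $\Phi$ at most doubles. Below this child, $H$ is bipartite and $U$ has no nodes, so Step 4 does not occur again. ∎

**Lemma 15.** *Every terminal state with at least two cells in $U$ defines a piece.*

*Proof.* Properties (P3) and (P4) hold since Steps 3 and 4 do not apply.

Moving a full vertex $u$ to $Y$ increases each of $\omega$ and $\beta$ by at most $r$. As Step 1 does not apply,
$$g(b(u))+\mu\deg(u,Y)<(\eta+\varepsilon)r.$$
Thus $b(u)<(\eta+3\varepsilon)r$, and a high vertex has fewer than $2\mu r$ neighbors in $Y$. Vertices in nodes are never high.

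Let $y\in Y$ have $n_1$ edges of $H\cup R_1$ to high vertices and $n_0$ such edges to other vertices. Removing $y$ would increase $\Phi$, so
$$n_0+n_1/2+\mu\deg(y,Y)>\eta r.$$
By the Beck–Fiala theorem [2], some $R_2\subseteq E(G[Y])$ has degree $\mu\deg(y,Y)\pm2$ at each $y$. Put $R=R_1\cup R_2$. Then $R$ has maximum degree at most $3\mu r$, and $y$ has at least $\eta r+n_1/2-2$ edges in $H\cup R$. Property (P1) follows.

Property (P2) is clear for edges inside $U$. For an edge $yu\in H$ with $y\in Y$, the count in (P2) is at most $r-\eta r-n_1/2+2+b(u)$. If $u$ is not high, this is at most $(1-\varepsilon)r+2$. If $u$ is high, then $n_1\ge8\varepsilon r$ because Step 2 does not apply, and the same bound follows. ∎

### 6.3 Dynamic Programming

*Proof of Theorem 1.* Apply Rule 1 exhaustively and build the tree. The terminal sets $U$ are disjoint, and none of them meets any set $Y$. So we can apply Theorem 2 to the terminal pieces one after another.

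Let $G'$ be the resulting equivalent instance, with degrees $\deg'$. It has $O(n/r)$ cells other than full vertices. Restrict all edge sets in the tree to $G'$, and regard the sets $A$ of the terminal states as leaves. For an edge set $A$ of $G'$, put
$$\dim(A)=\prod_v\binom{\deg'v}{\partial A(v)}.$$
The set $A$ of every state has $\dim(A)\le e^{\omega}=2^{O(n)}$.

The same bound holds for every subset of a leaf. Its ends outside $U$ are paid for by $\omega$. Its ends in $U$ cost at most $r$ in Step 1, at most $O(\Phi)$ in Step 4, and at most $\beta$ in a terminal state. The leaf at the root has $O(n)$ edges. Splitting the leaves into single edges, we obtain a binary decomposition of $E(G')$ in which every set has dimension $2^{O(n)}$.

Work over a prime field with more than $r$ and at most $2r$ elements. For a vertex $v$ and a color $c$, let $u_{v,c}=(1,c,\dots,c^{\deg'v-1})$. To a coloring $\varphi$ of $A$, assign the tensor
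$$\bigotimes_v\ \bigwedge_{e\in A,\,e\ni v}u_{v,\varphi(e)},$$
which lies in a space of dimension $\dim(A)$. The tensor of a union of two colorings is a bilinear function of their tensors. For $A=E(G')$, the tensor is a product of Vandermonde determinants, so it is nonzero exactly when $\varphi$ is proper.

The *pattern* of $\varphi$ records, for each color and each cell that is not a full vertex, the parity of the number of edge ends of that color in the cell. There are $2^{r\cdot O(n/r)}=2^{O(n)}$ patterns.

For each set of the decomposition and each pattern, we store colorings whose tensors form a basis of the span of the tensors of all colorings with that pattern. We compute these bases bottom-up, by combining all pairs of stored colorings and applying Gaussian elimination.

The instance has a solution exactly when the span for the prescribed pattern at the root is nonzero. Every step takes $2^{O(n)}$ time. ∎

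Corollary 1 follows because, in a triangle-free graph, any two adjacent edges form an induced path.

## 7 Conclusion

Edge Coloring can be solved in single-exponential time in the number of vertices. The proof depends on the freedom to exchange two colors along a chain, which the list variants of [14, 4] lack.

Several questions remain open. Our algorithm only decides whether a coloring exists, because we have not made the extension theorem constructive. We do not know whether polynomial space, or a moderate base of the exponential, can be achieved together with the $2^{O(n)}$ bound. The proof also uses throughout that the graph is simple, and it does not cover the problem of finding a largest $c$-edge-colorable subgraph.
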